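# Simple weight modules over Yangians and quantum affine algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple weight modules with finite-dimensional weight spaces over the Yangian, the quantum loop algebra and the untwisted quantum affine algebra of every simple Lie algebra. Cuspidal modules exist only in types A and C. They are twisted localizations of explicit highest weight modules.

## 0. Introduction

Fernando [F] and Mathieu [M] classified the simple weight modules with finite-dimensional weight spaces over a simple Lie algebra $\mathfrak g$. Dimitrov and Grantcharov [DG] did the same for affine Lie algebras. They read off a parabolic subalgebra from the root vectors that act injectively. They then apply twisted localization, one root at a time, to reduce cuspidal modules to highest weight modules with bounded multiplicities. We use this method for the affine quantum groups.

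To my knowledge, the best previous results are the following.

* For quantum affine algebras, Chari and Greenstein [CG] classified the integrable modules. Mukhin and Young [MY] classified the highest $\ell$-weight modules. Liu [Li] constructed and studied multiplicity-free modules.
* For Yangians, the highest weight case is in [BFM]. Zhou, Tan and Xia [ZTX] classified the simple weight modules of $Y(\mathfrak{sl}_2)$ that have a one-dimensional weight space, and gave examples of multiplicity two.
* For $U_q(\mathfrak g)$, Pedersen [P] treated cuspidal modules of types A and C. Futorny and Liu [FL] showed that cuspidal modules occur exactly in types A, B and C, and constructed multiplicity-free examples.

**What is new.** Theorem 1 is the complete classification, with isomorphism criterion, for $Y(\mathfrak g)$ and $U_q(L\mathfrak g)$, in every type and for arbitrary finite multiplicities. It also covers $U_q(\mathfrak g)$, including type B. Theorem 2 is the classification for the untwisted algebra $U_q(\hat{\mathfrak g})$ with derivation, at every level.

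As in [MY], $q\in\mathbb C^\times$ is transcendental. Twisted quantum affine algebras are not treated. Section 2 adapts [DG], the trace functions of Section 4 are Mathieu's idea, and quantum twisting automorphisms appear in [P].

## 1. Statement of results

### 1.1 Notation

Let $\mathfrak g$ have simple roots $\alpha_i$ ($i\in I=\{1,\dots,n\}$), roots $\Delta$, root lattice $Q$ and Weyl group $W$. Fix an invariant form for which all $d_i=(\alpha_i,\alpha_i)/2$ are positive integers. Put $q_i=q^{d_i}$ and $a_{ij}=(\alpha_i^\vee,\alpha_j)$.

The algebra $A$ is $U(\mathfrak g)$ or $Y(\mathfrak g)$ (the *additive* cases), or $U_q(\mathfrak g)$ or $U_q(L\mathfrak g)$ (the *multiplicative* cases). Its subalgebra $U(\mathfrak g)$ or $U_q(\mathfrak g)$ is denoted $A_f$. The braid automorphisms $T_i$ act on $A$, and ${}^wM$ is the twist of a module $M$ by $T_w$.

In the multiplicative cases we include $K_\nu$ for all $\nu$ with $(\nu,Q)\subset\mathbb Z$. This is harmless. A simple weight module of the usual algebra is graded by a $Q$-coset, so it extends, uniquely up to a one-dimensional module trivial on the usual algebra.

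Put $\mathbb G=\mathbb C$ in the additive cases. Otherwise fix $\log q$ and put $\mathbb G=\mathbb C/\{y:q^y=1\}\cong\mathbb C^\times$. Weights are elements $\mu$ of the algebraic group $X=Q\otimes\mathbb G$, with $K_\nu$ acting by $q^{(\mu,\nu)}$. Write $\mu_i=(\mu,\alpha_i^\vee)$.

Let $[m]_i=m$ in the additive cases, and $[m]_i=(q_i^m-q_i^{-m})/(q_i-q_i^{-1})$ otherwise. Call $m\in\mathbb G$ *$i$-integral* if $[m+k]_i=0$ for some $k\in\mathbb Z$.

Let $\mathcal W$ be the category of weight modules with finite-dimensional weight spaces. A simple module in $\mathcal W$ is *cuspidal* if all $e_i,f_i$ act bijectively.

### 1.2 Facts we quote

**(F1)** [B, CP, He] We have $A=A^-\otimes A^0\otimes A^+$. The algebras $A^\pm$ are generated by the Drinfeld generators $x^\pm_{i,r}$, with only $r=0$ when $A=A_f$. The commutative algebra $A^0$ is generated by the Cartan part and the coefficients of the currents $\phi_i(u)$.

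For $J\subset I$, let $A_J$ be generated by $A^0$ and the $x^\pm_{j,r}$, $j\in J$. Let $Z_J$ be generated by those linear combinations of the nonconstant coefficients of the $\log\phi_i$ that commute with $A_J$. The Cartan matrix of $J$ and its $q$-analogues are invertible. Hence $A^0$ is generated by $Z_J$, the Cartan part, and the $\phi_j$ with $j\in J$.

An *$\ell$-weight* is a character $\Psi$ of $A^0$. It consists of a weight, always written $\lambda$, and the eigenvalues $\Psi_i$ of the currents. In a product of $\ell$-weights, the weights add and the $\Psi_i$ multiply. Let $L(\Psi)$ be the simple highest weight module. Call $\Psi_i$ *dominant* if, for a polynomial $P$, it equals
$$\frac{P(u+d_i)}{P(u)}\quad\text{(Yangian)},\qquad \pm q_i^{\deg P}\frac{P(q_i^{-2}u)}{P(u)},\ \ P(0)=1\quad\text{(loop algebra)}.$$

**(F2)** [BFM, CP, MY] $L(\Psi)\in\mathcal W$ if and only if $\Psi$ is *rational*, meaning that each $\Psi_i$ is a rational function. (For $U_q(L\mathfrak g)$, the two currents $\phi_i^\pm$ must give expansions of the same function.) In that case $f_i$ is locally nilpotent if and only if $\Psi_i$ is dominant. A tensor product of highest weight vectors is a highest weight vector with the product $\ell$-weight.

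**(F3)** [Mo, §3.3; MY, §4] In rank one, every $L(\Psi)\in\mathcal W$ is a tensor product of simple highest weight evaluation modules. At node $i$, the evaluation module with highest weight $m$ and parameter $b$ has $\ell$-weight
$$\psi_{m,b}=\frac{u-b+d_im/2}{u-b-d_im/2},\qquad\text{respectively}\qquad \psi_{m,b}=\frac{q_i^m-bu}{1-q_i^mbu}.$$

When $A=A_f$, an $\ell$-weight is just a weight and is always rational. Then $\psi_{m,b}$ means the weight $m$, and $\Psi_i$ is dominant if $[\lambda_i-k]_i=0$ for an integer $k\ge0$.

**(F4)** [Lu, §6.1] If a highest weight $A_f$-module of weight $\lambda$ has a singular vector of weight $\lambda-\gamma$, then $2(\lambda+\rho,\gamma)=(\gamma,\gamma)$ in $\mathbb G$. Modules with integral weights in the BGG category split according to the Casimir value $|\lambda+\rho|^2$.

### 1.3 The modules

Number diagrams of types A, B, C as in Bourbaki, fixing one orientation in type A. The rank two diagram with a double edge may be read as $B_2$ or as $C_2$.

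Call $\Psi$ **standard** if $\Psi_1,\dots,\Psi_{n-1}$ are dominant, $\Psi_n$ is not, and $\Psi_n=\psi_{m,b}\cdot(\text{dominant})$, where:

* in type A, $m$ is arbitrary;
* in type C, $m=-1/2$;
* in type B, which is allowed only for $A=U_q(\mathfrak g)$, $q_n^m=\sqrt{-1}\,q_n^{-1}$.

For $x=\sum x_i\alpha_i\in X$, put $x_0=0$ and $m_k(x)=x_k-x_{k-1}$ for $1\le k\le n$. In type C, use $m_n(x)=2x_n-x_{n-1}$ instead. In type A, also put $m_{n+1}(x)=m-x_n$. Call $x$ **regular** if no $m_k(x)$ is $1$-integral.

For arbitrary $\mathfrak g$, a **datum** $(J,\Psi,x)$ consists of a subset $J\subset I$, a rational $\Psi$ that is standard on each component of $J$, and an $x\in Q_J\otimes\mathbb G$ that is regular on each component. Put
$$M(J,\Psi,x)=L(\Psi)\langle x\rangle ,$$
the twisted localization defined in §2.1. Let $J'$ be the set of nodes $i\notin J$, not adjacent to $J$, with $\Psi_i$ dominant.

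Two operations describe the coincidences among these modules.

First, let $\Gamma_J$ be the finite group of one-dimensional modules of weights $\sum_{j\in J}y_j\alpha_j$ with all $[y_j]_j=0$. We identify them with their $\ell$-weights. This group is trivial in the additive cases.

Second, suppose that $\lambda_j$ is not $j$-integral and that a factorization (F3) of $\Psi_j$ has exactly one infinite-dimensional factor, $\psi_{m,b}$. The **partner** $\Psi^\dagger$ at $j$ has weight $\lambda-(m+1)\alpha_j$, has $j$-th component $\Psi_j\psi_{-m-2,b}/\psi_{m,b}$, and agrees with $\Psi$ on $Z_{\{j\}}$.

**Theorem 1.**

(a) *Each $M(J,\Psi,x)$ is a simple module in $\mathcal W$. It is cuspidal exactly when $J=I$.*

(b) *Every simple module in $\mathcal W$ is isomorphic to some ${}^wM(J,\Psi,x)$ with $w$ minimal in $wW_{J\cup J'}$. It determines $w$, $J$ and the module $M(J,\Psi,x)$.*

(c) *$M(J,\Psi,x)\cong M(J,\Psi',x')$ if and only if the following three conditions hold:*

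* *the components of $J$ are read in the same way;*
* *$\lambda-x\equiv\lambda'-x'\pmod{Q_J}$;*
* *$\Psi'$ arises from $\Psi$ by multiplying by an element of $\Gamma_J$ and taking partners at the last nodes of some components of type $A_1$ or B.*

For example, $Y(\mathfrak g)$ has cuspidal modules only in types A and C. For $n\ge2$ they correspond bijectively to pairs consisting of a standard $\Psi$ and a regular class $x\in\mathfrak h^*/Q$.

Now let $\hat U=U_q(\hat{\mathfrak g})$ be the untwisted quantum affine algebra, with nodes $\hat I$, central element $K_\delta$ and degree element $D$. A $U_q(L\mathfrak g)$-module $V$ gives loop modules $V[z^{\pm1}]$. An element $a$ of degree $k$ acts as $az^k$, and $D$ acts on $Vz^k$ by $cq^k$ for a fixed $c\neq0$.

**Theorem 2.** *Up to braid, Chevalley and sign automorphisms, the simple weight $\hat U$-modules with finite-dimensional weight spaces are exactly the following.*

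(a) *The simple quotients of modules parabolically induced from cuspidal modules of the finite type Levi subalgebras $\hat U_J$, $J\subsetneq\hat I$. These cuspidal modules are given by Theorem 1 on each component. The case $J=\emptyset$ gives highest weight modules.*

(b) *The simple summands of $V[z^{\pm1}]$, where $V=M(J,\Psi,x)$ and some $\Psi_i$ is nonconstant.*

*In (b), let $r$ be maximal such that all $\Psi_i$ are functions of $u^r$. Then $V[z^{\pm1}]$ is a direct sum of $r$ simple modules that differ by grading shifts. Each of them determines $V$ up to a spectral automorphism.*

## 2. Injective roots and twisted localization

### 2.1 Localization

A *root pair* is $(e,f)=(Te_i,Tf_i)$, where $T$ is a product of the $T_j^{\pm1}$. Its entries are *root vectors*.

**Lemma 1.** *The powers of a root vector $f$ form an Ore set. On $A[f^{-1}]$, conjugation $\operatorname{Ad}f$ is locally unipotent in the additive cases. Otherwise it is diagonalizable with eigenvalues in $q^{\mathbb Z}$.*

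*Proof.* We may take $f=f_i$. In the additive cases, $A$ is generated by copies of the adjoint representation, so $\operatorname{ad}f$ is locally nilpotent.

Otherwise let $l,r$ be left and right multiplication by $f$. Each Chevalley generator, including those of node $0$, is killed by a product of distinct factors $l-cr$. The values of $c$ are:

* $q^{(\nu,\alpha_i)}$ for $K_\nu$;
* $1$ for $f_i$ and for $e_j$ with $j\ne i$;
* $1,q_i^{\pm2}$ for $e_i$;
* $q_i^{a_{ij}},q_i^{a_{ij}+2},\dots,q_i^{-a_{ij}}$ for $f_j$ with $j\neq i$, by the Serre relation.

By the Leibniz rule, every element is killed by a product of factors $l-q^kr$. This gives the Ore conditions. After localization, the generators are sums of eigenvectors. ∎

In particular, the vectors killed by a power of $f$ form a submodule of any module.

The automorphism $(\operatorname{Ad}f)^y$ is defined for every $y\in\mathbb G$ and is regular in $y$. Let $M[f^{-1}]^y$ be $M[f^{-1}]$ with $a$ acting as $(\operatorname{Ad}f)^{-y}a$. We write its vectors as $f^yv$. If $f$ has weight $-\alpha$, this shifts weights by $-y\alpha$. The list of eigenvalues above shows:

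$(*)$ If $[y]_i=0$, then twisting at $f_i$ by $y$ is tensoring with the one-dimensional module of weight $-y\alpha_i$.

For a component of $J$ with nodes $1,\dots,n$, consider the root vectors $T_n\cdots T_{k+1}f_k$, $1\le k\le n$. Their weights are $-\beta_k$, where $\beta_k=s_n\cdots s_{k+1}\alpha_k$. The $\beta_k$ form a basis of the root lattice of the component. In types A, B, C they all involve $\alpha_n$.

The $q$-commutator of two of these vectors is a combination of monomials in the intermediate ones [LS]. It vanishes because the $\beta_k$ are linearly independent.

So these vectors, taken over all components, generate an Ore set $S$, and their conjugations commute. For $x=\sum y_k\beta_k$, let $M\langle x\rangle$ be $M[S^{-1}]$ twisted at the $k$-th vector by $y_k$, for all $k$. This shifts weights by $-x$.

### 2.2 Parabolic induction

For simple $M\in\mathcal W$, let $R=R(M)$ be the set of roots $\alpha$ such that some ray $\mu+\mathbb Z_{\geq0}\alpha$ contains infinitely many weights. Let $C(M)$ be the real cone spanned by $R$.

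**Lemma 2.** *A root vector of weight $\alpha$ is injective on $M$ if $\alpha\in R$, and locally nilpotent otherwise. We have $R=C(M)\cap\Delta$. If $\pm\alpha\notin R$, then $s_\alpha R=R$.*

*Proof.* Let $(e,f)$ be a root pair with $e$ of weight $\alpha$. By Lemma 1, $e$ is injective or locally nilpotent. If it is injective, then $\alpha\in R$.

Suppose that $e$ is locally nilpotent and $\alpha\in R$. Then there are nonzero vectors $v_k\in M_{\mu+k\alpha}$ killed by $e$, for arbitrarily large $k$. For large $k$ we have $f^kv_k\ne0$. These vectors give infinitely many Casimir eigenvalues on $M_\mu$, which is impossible.

A root in $C(M)$ has a positive multiple in $\mathbb Z_{\geq0}R$, so it lies in $R$. If $\pm\alpha\notin R$, the root pair acts integrably. The support is then invariant under an affine reflection with linear part $s_\alpha$. ∎

A *$J$-layer* of $M$ is the sum of the weight spaces over one $Q_J$-coset. A nonzero layer is *top* if all $x^+_{i,r}$ with $i\notin J$ kill it. By (F1), a top layer of a simple module is a simple $A_J$-module, all other layers lie below it, and it determines the module.

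**Proposition 3.** *Let $M\in\mathcal W$ be simple. After a braid twist, there are disjoint orthogonal subsets $J,J'\subset I$ with*
$$R=\Delta_J\cup(\Delta^-\setminus\Delta_{J\cup J'}),$$
*and $M$ has a top $J$-layer. No twist is needed if $R\setminus(-R)\subset\Delta^-$.*

*Proof.* Put $C=C(M)$ and $F=\{\alpha:\pm\alpha\notin R\}$. Choose a linear form $\varphi$ that vanishes on $C\cap-C$ and is negative on the rest of $C$. Average it over the group generated by the reflections in $F$.

The roots on which $\varphi$ vanishes are now $F\sqcup(R\cap-R)$. These two sets are orthogonal. Indeed, for $\alpha\in F$ and $\beta\in R\cap-R$, the multiple $\beta-s_\alpha\beta$ of $\alpha$ lies in $C\cap -C$, so it is zero. Making $\varphi$ dominant gives the formula for $R$.

The support is $Q_J$-invariant. Each $Q_{J'}$-coset has a unique $J'$-dominant weight that is minuscule or zero on each component of $J'$. Call this weight *central*. If the coset meets the support, then its central weight lies in the support, by integrability. The intersection is also finite, since otherwise some root string through the central weight would be infinite.

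Fix a weight $\mu$ of $M$. For $i\notin J\cup J'$ put $\tilde\alpha_i=\sum_{w\in W_{J'}}w\alpha_i$, which is orthogonal to $J'$. Modulo $Q_{J\cup J'}$, every element of $\mu+Q^+$ is congruent to a central weight $\nu+\sum k_i\tilde\alpha_i$, with $k_i\ge0$ and $\nu$ in a fixed finite set.

If this class meets the support, then $\nu+\sum k_i\tilde\alpha_i$ is a weight. Adding roots from $R$ shows that $\nu+k_i\alpha_i$ is a weight. Since $\alpha_i\notin R$, this bounds $k_i$.

So only finitely many nonzero $J$-layers lie above $\mu$. A maximal one is top. ∎

If $M$ is infinite-dimensional, it follows that $R$ generates $Q$.

For $L=L(\Psi)\in\mathcal W$, put $\Sigma(L)=\{i:\Psi_i\text{ is not dominant}\}$. Then $C(L)=\sum_{i\in\Sigma(L)}\mathcal C_i$, where $\mathcal C_i$ is the cone spanned by the negative roots involving $\alpha_i$.

### 2.3 Bounded modules

A module is *bounded* if its support lies in one $Q$-coset and its multiplicities are bounded. Its *degree* is the largest multiplicity. Cuspidal modules are bounded.

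Let $M$ be simple, bounded and infinite-dimensional, of degree $d$. By injectivity, the multiplicity equals $d$ on a translate of $\mathbb Z_{\geq0}R$. We call the weights of multiplicity $d$ *deep*. They are Zariski dense in $X$.

**Lemma 4.** *If two such modules lie in the same coset and the interiors of their cones meet, then they have a common deep weight. Every bounded module has finite length.*

*Proof.* Choose $\gamma\in Q$ in both interiors. After scaling, $\gamma$ is, for each of the two modules, a combination of all elements of $R$ with positive integer coefficients. Since $R$ generates $Q$, the weight $\mu+k\gamma$ is deep for both modules when $k\gg0$.

In the same way, finitely many infinite-dimensional simple subquotients with the same $R$ share a weight. Finite-dimensional ones share the central weight of the coset. So a module of degree $d$ has length at most $2^{|\Delta|}d$. ∎

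The next lemma is the reduction step of [DG].

**Lemma 5.** *Let $M\in\mathcal W$ be simple, and let $(e,f)$ be a root pair of weights $\pm\alpha\in R(M)$. For some $y$, the module $M[f^{-1}]^y$ has a simple submodule $N$ with*
$$-\alpha\in R(N)\subset R(M)\setminus\{\alpha\},\qquad M\cong N[f^{-1}]^{-y}.$$

*Proof.* Both $e$ and $f$ are bijective on $M$. Take a weight vector $v$ that is an eigenvector of the Casimir element of the pair. Twisting fixes this element.

So $fe$ acts on $f^yv$ by a quadratic polynomial in $y$ in the additive cases. Otherwise it acts by $c_0+c_1q_\alpha^{2y}+c_2q_\alpha^{-2y}$ with $c_1c_2\neq0$. Choose $y$ so that this scalar vanishes. Then $ef^yv=0$.

The module $M'=M[f^{-1}]^y$ is simple over $A[f^{-1}]$. Hence any two nonzero $A$-submodules intersect, and each meets the $\alpha$-string through $f^yv$. This string has finite length over the root pair, by Lemma 4.

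Therefore the intersection $N$ of all nonzero submodules is nonzero and simple. It lies in the $e$-torsion submodule, and $N[f^{-1}]=M'$. Comparing supports gives the claims about $R(N)$. ∎

## 3. Bounded highest weight modules

Let $L$ be a bounded infinite-dimensional simple highest weight module, and let $j\in\Sigma(L)$. A *move at $j$* replaces $L$ by an infinite-dimensional composition factor of $L[f_j^{-1}]/L$, twisted by $T_j$.

Before twisting, such a factor has $R\subset s_j\Delta^-$. So the result $L'$ is again a bounded highest weight module. The quotient $L[f_j^{-1}]/L$ vanishes at the deep weights of $L$, so Lemma 4 gives
$$\operatorname{int}C(L)\cap\operatorname{int}s_jC(L')=\emptyset.\tag{1}$$

**Proposition 6.** *The algebra $\mathfrak g$ has type A, B or C. In types B and C we have $\Sigma(L)=\{n\}$, for one of the two readings if $n=2$. In type A, a sequence of moves leads to $\Sigma=\{n\}$.*

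*Proof.* **Step 1.** *Let $j\in\Sigma(L)$. Let $I'$ be a component of $I\setminus\{j\}$, and let $i\in I'$ be adjacent to $j$. Then $I'$ has type A, the node $i$ is an end of $I'$, and $\Sigma(L)\cap I'\subset\{i\}$.*

A simple $A_f$-submodule of $L$ has the same $R$, so we may assume $A=A_f$. If $v$ is the highest vector, then $f_j^yv$ is singular for $I'$. Hence the simple $I'$-module of highest weight $\lambda-y\alpha_j$ is bounded.

By (F4), for all but countably many $y$, this module is parabolically induced from the simple $(I'\setminus\{i\})$-module $L_0$ of the same highest weight. Its character is then
$$\operatorname{ch}L_0\cdot\prod_\beta(1-e^{-\beta})^{-1},$$
where $\beta$ runs over the positive roots of $I'$ involving $\alpha_i$.

These roots span the root space of $I'$. Boundedness forces them to be linearly independent and $L_0$ to be finite-dimensional. They are independent only for an end node of type A. This proves Step 1.

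**Step 2.** *Some move at $j$ has $j\in\Sigma(L')$. If $i\notin\Sigma(L)$ is joined to $j$ by a simple edge, then some move at $j$ has $i\in\Sigma(L')$.*

The quotient $L[f_j^{-1}]/L$ has finite length and has the weights $\lambda+k\alpha_j$ for all $k>0$. This proves the first claim.

For the second, let $[\lambda_i-k]_i=0$ with $k\ge0$. By $s_i$-symmetry, a weight $\lambda-a\alpha_i-b\alpha_j$ of $L$ satisfies $a\le k+b$. Since $-\alpha_i-\alpha_j\in R(L)$, the localization has such weights for all $a\ge0$ and $b\in\mathbb Z$. So the quotient has an infinite ray in the direction $-\alpha_i-\alpha_j$. The reflection $s_j$ sends this direction to $-\alpha_i$.

**Step 3.** By Step 2, a node of $\Sigma$ can be moved along simple edges.

* In types D and E, move it to an end node adjacent to the branch node.
* In type $F_4$, move it to an end node.
* In types B and C with $n\ge3$, move any node $j<n$ of $\Sigma$ to node $1$.

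Each of these contradicts Step 1.

In rank two, choose a move with $j\in\Sigma(L')$. The two cones in (1) lie in one half-plane, so their angles sum to at most $\pi$. In $G_2$ the cone $\mathcal C_j$ has angle $2\pi/3$, which excludes this type. In $B_2$ it has angle $\pi/2$, whereas $\Sigma(L)=I$ would give $C(L)$ the angle $3\pi/4$. So $\Sigma(L)$ is a single node.

In type A, arrange $n\in\Sigma(L)$ and make a move at $n$ with $n\in\Sigma(L')$. By Step 1, both sets lie in $\{n-1,n\}$. The point $-\omega_{n-1}$ is interior to $\mathcal C_{n-1}$ and fixed by $s_n$. By (1), the two sets cannot both contain $n-1$. ∎

**Proposition 7.** *In type C, $\lambda_n+\frac12$ is $n$-integral. In type B, $A$ is multiplicative and $q_n^{2\lambda_n}\in-q_n^{2\mathbb Z}$.*

*Proof.* The claims depend only on $\lambda+Q$. Passing to a simple submodule of the top $\{n-1,n\}$-layer, we may assume that $A=A_f$ has rank two. Write $i=n-1$ and $j=n$.

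Suppose that $\lambda_j$ is not $j$-integral. Then $f_j^{\lambda_j+1}v$ is a singular vector in a bounded module, and its weight is not dominant at $j$. By Proposition 6, its weight is dominant at $i$. Hence $a_{ij}(\lambda_j+1)$ is $i$-integral. This gives both claims.

It remains to exclude $j$-integral $\lambda_j$. Tensoring with a finite-dimensional module, we may assume $\lambda=k\omega_i-\omega_j$ with $k\ge0$.

Let $V=L(k\omega_i)$. Every weight $\nu\neq k\omega_i$ of $V$ satisfies $|\omega_i+\nu|<|(k+1)\omega_i|$. By (F4), the Verma module $M(\lambda)$ is therefore a summand of $M(-\omega_j)\otimes V$. This gives a nonzero map $M(-\omega_j)\to L(\lambda)\otimes V^*$. So $L(-\omega_j)$ is bounded.

Let $v$ now be the highest vector of $M(-\omega_j)$. The parabolic Verma module $M(-\omega_j)/Af_iv$ is unbounded. It must therefore have a singular vector of some weight $-\omega_j-\gamma$ with $\gamma\ne0$. We have $|\omega_i-\gamma|=|\omega_i|$ and $(\omega_i-\gamma,\alpha_i)>0$. In the usual coordinates $\omega_i=\varepsilon_1$, which forces $\gamma=\varepsilon_1+\varepsilon_2$.

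In type C, this weight space is spanned by $f_if_jv$, and $e_if_if_jv=[2]_if_jv\neq0$.

In type B, it is spanned by $f_jf_if_jv$ and $f_if_j^2v$. With target vectors $f_j^2v$ and $f_if_jv$, the map $(e_i,e_j)$ has matrix
$$\begin{pmatrix}1&[2]_i\\-1&-[2]_j^2\end{pmatrix},$$
whose determinant is $-2$.

So there is no singular vector in either case, a contradiction. ∎

## 4. Cuspidal modules

In this section $J=I$ and $\Gamma=\Gamma_I$.

### 4.1 Families

Let $H\subset A$ be the subalgebra of weight zero. A nonzero weight space of a simple weight module is a simple $H$-module, and it determines the module. So the traces of $H$ on weight spaces determine the composition factors of a bounded module.

A *family of degree $d$* is a function $t:H\times X\to\mathbb C$, regular in the second variable, with two properties. Each $t(\cdot,\mu)$ is the character of a $d$-dimensional $H$-module, and one of these modules is simple. The module is then simple on a dense open subset of $X$, namely where the form $t(ab,\mu)$ has rank $d^2$.

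A bounded module of degree $d$ *belongs to $t$* if every $d$-dimensional weight space $M_\mu$ has character $t(\cdot,\mu)$. It is *full* if every weight in its coset has multiplicity $d$. A *member* of $t$ is an infinite-dimensional simple module belonging to $t$. A member determines $t$, because its deep weights are dense.

**Lemma 8.**

(a) *A bounded simple module $M$ on which $S$ acts injectively is a member of a family. All $M\langle x\rangle$ are full and belong to that family.*

(b) *The infinite-dimensional composition factors of a full module belonging to $t$ are exactly the members in its coset.*

(c) *If a root vector $f$ is injective on a member $M$, then the infinite-dimensional composition factors of $M[f^{-1}]^y$ are members.*

(d) *Members with the same coset and the same cone are isomorphic.*

*Proof.* (a) The $\beta_k$ form a basis of $Q$, so $M[S^{-1}]$ is full. Fix a deep weight $\mu$, and let $t(a,\mu-x)$ be the trace of $a$ on $M\langle x\rangle_{\mu-x}$. This is regular by Lemma 1. Twisting by $x\in Q$ is inner, so $t$ gives the traces on all weight spaces.

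(b) An infinite-dimensional factor has dense support. It therefore has a weight at which $t$ is simple, so it has degree $d$ and belongs to $t$. Conversely, a member in the coset shares a simple weight space with the full module.

(c) First, if a module $E$ belongs to $t$ and $f$ is injective on $E$, then $E[f^{-1}]^y$ belongs to $t$. Indeed, let $E[f^{-1}]_\mu$ have dimension $d$. The trace of $(\operatorname{Ad}f)^{-y}a$ on it equals $t(a,\mu-y\alpha)$ for all large integers $y$, and hence for all $y$.

Now localize $M$ successively at root vectors for all roots in $R(M)$. Each step is an essential extension, so injective root vectors stay injective. Since $R(M)$ generates $Q$, the result $E$ is full. Apply (b) to $E[f^{-1}]^y\supset M[f^{-1}]^y$.

(d) By Lemma 4, the two members have a common deep weight. ∎

### 4.2 Oscillators

Let $\Psi$ be standard, with parameters $m,b$. Choose $\lambda^0\in X$ with $\lambda^0_i=0$ for $i<n$ and $\lambda^0_n=m$. Let $\mathcal O$ have basis $|x\rangle$, $x\in X$, where $|x\rangle$ has weight $\lambda^0-x$.

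Each generator below sends $|x\rangle$ to the basis vector of the appropriate weight, multiplied by the listed coefficient. Here $m_k=m_k(x)$ and $[\cdot]=[\cdot]_1$.

| node $i$ | $e_i$ | $f_i$ |
|---|---|---|
| $1\le i<n$, and $i=n$ in type A | $[m_i]$ | $[m_{i+1}]$ |
| $n$, type C | $-[m_n][m_n-1]/[2]^2$ | $1$ |
| $n$, type B | $\sqrt{-1}\,\frac{q_n+q_n^{-1}}{q_n-q_n^{-1}}[m_n]$ | $1$ |
| $0$, type A | $[m_{n+1}]$ | $[m_1]$ |
| $0$, type C | $1$ | $-[m_1][m_1-1]/[2]^2$ |

These are the oscillator representations of [Ha, KO] with arbitrary exponents. The relations are polynomial identities in the $m_k$ or the $q^{\pm m_k}$, and follow by substitution. The last two rows are used only for $U_q(L\mathfrak g)$.

For the Yangian of type A, use the evaluation homomorphism. In type C, let Drinfeld's generators $J(\cdot)$ act by zero [CP, §12.1]. This respects the cubic relation, which is the only higher relation needed in rank at least two. Indeed, its right side takes values in a copy of
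$$\ker(\Lambda^2\mathfrak g\to\mathfrak g)=L(2\theta-\alpha_1),$$
where $\theta$ is the highest root. But $U(\mathfrak g)$ acts through the even Weyl algebra, which is $\bigoplus_kL(k\theta)$ as a $\mathfrak g$-module.

Let $\mathcal O(x)$ be the span of the $|y\rangle$ with $y\in x+Q$. Let $O\subset\mathcal O(0)$ be the submodule where $m_1,\dots,m_n\ge0$.

In $O$, the weight $\lambda^0-\alpha_i$ has multiplicity $\delta_{in}$. So, after a spectral automorphism, the highest vector $|0\rangle$ has $\ell$-weight $\Psi^0=(1,\dots,1,\psi_{m,b})$. The module $V=L(\Psi/\Psi^0)$ is finite-dimensional.

**Lemma 9.** *The module $L(\Psi)$ is bounded. Every composition factor of $L(\Psi)\langle x\rangle$ occurs in $\mathcal O(x)\otimes V$, and the converse holds if $O\otimes V$ is simple. If $x$ is regular, then $L(\Psi)\langle x\rangle$ is simple and cuspidal. Otherwise it has no cuspidal factor.*

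*Proof.* By (F2), $L(\Psi)$ is a subquotient of the bounded module $O\otimes V$. The infinite-dimensional factors $L_1,\dots,L_p$ of $O\otimes V$ have cones inside $\mathcal C_n$. They are therefore highest weight modules with $\Sigma=\{n\}$.

At weights far inside this cone, the trace of $H$ on $(\mathcal O\otimes V)_\mu$ is the sum of the families of the $L_k$. By regularity, this holds for all $\mu$. Hence $\mathcal O(x)\otimes V$ and $\bigoplus_kL_k\langle x\rangle$ have the same composition factors.

If $x$ is regular, all $e_i,f_i$ are bijective on $\mathcal O(x)$. By triangularity in the weights of $V$, they are bijective on $\mathcal O(x)\otimes V$, and so on its subquotients. By Lemma 8(b), every factor of $L(\Psi)\langle x\rangle$ is then full. So there is only one factor.

If some $m_k(x)$ is $1$-integral, the vanishing of $[m_k]$ splits $\mathcal O(x)$ into a submodule and a quotient, each supported in a half-space. Then no factor is cuspidal. ∎

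**Lemma 10.** *Let $L=L(\Psi)$ be bounded with $\Sigma(L)=\{n\}$. If $\lambda_n$ is not $n$-integral, then $L(\Psi^\dagger)$ is in the same family. In every case, $\Psi$ or $\Psi^\dagger$ is standard.*

*Proof.* The top $\alpha_n$-string of $L$ is simple, bounded and infinite-dimensional. Its factorization (F3) therefore has exactly one infinite-dimensional factor, say $\psi_{m,b}$. So the string is a simple module of the form $O\otimes V$ in rank one. In type A, this already shows that $\Psi$ is standard.

Suppose that $\lambda_n$ is not $n$-integral. In rank one, $\mathcal O((m+1)\alpha_n)$ has the evaluation module with $\ell$-weight $\psi_{-m-2,b}$ as a quotient. By Lemma 9, the top string of $L[f_n^{-1}]^{m+1}$ has a factor of highest $\ell$-weight $\Psi^\dagger_n$.

Twisting fixes $Z_{\{n\}}$, and a top string of a simple module is simple. So $L(\Psi^\dagger)$ is a factor of $L[f_n^{-1}]^{m+1}$, and Lemma 8(c) applies.

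Now consider types B and C. Propositions 6 and 7 show that $\Psi^\dagger$ is defined and has $\Sigma=\{n\}$. Let $m^0$ be the parameter required in the definition of "standard". Modulo zeros of $[\cdot]_n$, Proposition 7 gives $m=m^0+k$ with $k\in\mathbb Z$. Then $-m-2$ equals $m^0-k-1$ in type C and $m^0-k$ in type B.

So one of $m$ and $-m-2$ is $m^0+l$ with $l\ge0$. By the formulas in (F3), the corresponding factor is some $\psi_{m^0,b'}$ times a dominant function.

It remains to exclude type B for $U_q(L\mathfrak g)$. There $(\alpha_{n-1}+\alpha_n,\alpha_n)=0$, so $\phi_{n-1}\phi_n$ commutes with all $x^\pm_{n,r}$. Therefore
$$\psi_{m,b}/\psi_{-m-2,b}=\Psi^\dagger_{n-1}/\Psi_{n-1}.$$
The right side is a ratio of dominant functions. It has equally many zeros and poles on each $q^{\mathbb Z}$-orbit.

Put $c=q_n^m$. The left side has zeros $c/b$ and $q_n^2c/b$, and poles $1/(cb)$ and $q_n^{-2}/(cb)$. Since $c^2\in-q^{\mathbb Z}$, the zeros and the poles lie in different orbits. This is a contradiction. ∎

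### 4.3 Every cuspidal module occurs

Let $M$ be cuspidal, with family $t$. Apply Lemma 5 repeatedly. By Lemma 8(c), we reach a member with $R\cap-R=\emptyset$. By Proposition 3, a braid twist of it is a highest weight module. By Proposition 6 and Lemmas 8(c) and 10, some braid twist $t'$ of $t$ has a member $L(\Psi)$ with $\Psi$ standard.

To remove the twist, we show that $t'$ has a member with cone $w\mathcal C_n$ for every $w\in W$. The group $W$ acts on the linear parts of the $m_k$ by permutations in type A, and by signed permutations in types B and C. So $w\mathcal C_n$ is defined by sign conditions on $n$ of the $m_k$. Choose $x$ so that these $n$ values are integers.

Then $\mathcal O(x)$ has a filtration whose quotients are supported on the regions cut out by $m_k\ge0$ or $m_k<0$. One of these regions is a translate of $w\mathcal C_n$. Weights far inside it occur in the full module $L(\Psi)\langle x\rangle$. By Lemma 9, that module has an infinite-dimensional factor with cone inside $w\mathcal C_n$. Proposition 3 shows that the cone equals $w\mathcal C_n$.

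Hence $t$ itself has a member with cone $\mathcal C_n$. By Lemma 10, it has a member $L(\Psi)$ with $\Psi$ standard.

Choose $x$ so that $M$ and $L(\Psi)\langle x\rangle$ have the same support. Both are full and belong to $t$, so they are isomorphic. By Lemma 9, $x$ is regular.

### 4.4 Isomorphisms

By Lemma 8(d), two cuspidal modules are isomorphic exactly when their families and supports agree. It remains to decide which standard $\Psi'$ have the same family $t$ as a given standard $\Psi$.

Apply $(*)$ and Lemma 8(c) to a cuspidal member. This shows that tensoring with $\Gamma$ preserves $t$. So all $\Gamma$-translates of $\Psi$ give members. By Lemma 10, so do the $\Gamma$-translates of $\Psi^\dagger$, when it is defined.

Conversely, let $L(\Psi')$ be a member with $\Sigma=\{n\}$. It is a factor of $\mathcal O(y)\otimes V$, where $y=\lambda-\lambda'$.

Let $n\ge2$. Dominance at the nodes $i<n$ makes each $m_{i+1}(y)-m_i(y)$ $1$-integral. Also $m_1(y)$ is $1$-integral, since otherwise $e_1$ would be bijective on $L(\Psi')$. So $m_1(y),\dots,m_n(y)$ are all $1$-integral. Modulo $Q$ and $\Gamma$, this leaves one class of $y$ in type A, and two classes in types B and C.

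For $n=1$, the element $y$ is not regular. This leaves one class if $\lambda_1$ is $1$-integral, and two classes otherwise.

In all cases the classes are those of $\Psi$ and $\Psi^\dagger$. Lemma 8(d) now gives $\Psi'\in\Gamma\Psi$, or $\Psi'\in\Gamma\Psi^\dagger$ when there is a second class.

In type C, the second class contains no standard $\Psi'$. Indeed, a $\Gamma$-translate of $L(\Psi')$ is a factor of the orthant $m_k\ge0$ of $\mathcal O(\alpha_n/2)$, tensored with $V$. Hence $\lambda-\lambda'\in\alpha_n/2+Q^+$ modulo $\Gamma$. If $\Psi'$ were standard, the same would hold for $\lambda'-\lambda$. This is impossible because $\Gamma$ is finite.

Finally, the readings $B_2$ and $C_2$ give different families. Suppose that a member of a $B_2$ family is integrable at the short node $2$. Then $m-2m_2(y)$ is $2$-integral, so $m_2(y)$ is not $1$-integral. Thus $e_2$ is bijective on this member, a contradiction.

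This proves Theorem 1 for cuspidal modules.

## 5. Proof of Theorem 1

The remaining difficulty is to show that localization keeps the weight spaces finite-dimensional. The height induction below adapts an argument of Chari and Pressley.

**Lemma 11.** *If $L(\Psi)\in\mathcal W$ has a bounded top $J$-layer, then each of its $J$-layers is bounded.*

*Proof.* Write $x_{i,r}=x^-_{i,r}$. Let $\mathcal N$ be generated by the $x_{j,r}$ with $j\in J$, and let $\mathcal N_+$ be its augmentation ideal. For $i\notin J$ put
$$\mathcal B=\mathcal B_i=\sum_r\mathcal Nx_{i,r}\mathcal N,\qquad \bar{\mathcal B}=\mathcal B/\mathcal B\mathcal N_+.$$

Inverting the Cartan matrix, or its $q$-analogue, gives elements $\tau_i^\pm\in A^0$ with $[\tau_i^\pm,x_{k,r}]=\delta_{ik}x_{i,r\pm1}$. For the Yangian only $\tau_i^+$ is used, and for $A_f$ neither is. Let $\Lambda$ be the algebra generated by the operators $\operatorname{ad}\tau_i^\pm$. It acts on $\mathcal B$ by $\mathcal N$-bimodule maps.

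*Claim 1: $\bar{\mathcal B}$ and $\mathcal B/\mathcal N_+\mathcal B$ have finitely many weights.*

In the Verma module with trivial $\ell$-weight, the vectors $x_{j,r}v$ with $j\in J$ are singular and span an $A^0$-stable space. So $A^-/A^-\mathcal N_+$ is an $A$-module. By Lemma 1, it is $J$-integrable.

The space $\bar{\mathcal B}$ is one of its layers. Its set of weights is $W_J$-invariant and bounded above, hence finite. For the other quotient, apply the anti-automorphism $x_{k,r}\mapsto x_{k,-r}$ of $A^-$, or $x_{k,r}\mapsto(-1)^rx_{k,r}$ for the Yangian.

*Claim 2: each weight space of $\bar{\mathcal B}$ is finitely generated over $\Lambda$.*

This is clear for $A_f$, and for the weight $-\alpha_i$. Otherwise use induction on height. We have
$$\bar{\mathcal B}_\beta=\sum_{j\in J}\sum_sx_{j,s}P_j,\qquad P_j=\bar{\mathcal B}_{\beta+\alpha_j},$$
where each $P_j$ is finitely generated.

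The quadratic Drinfeld relation expresses $x_{j,s\pm1}x_{k,p}$ through terms $x_{j,s}x_{k,p'}$ and $x_{k,p'}x_{j,s'}$ with $|p'-p|\le1$. (For the Yangian only the plus sign is needed.) Apply it to finitely many monomial generators of $P_j$. We get
$$x_{j,s\pm1}P_j\subset x_{j,s}P_j+G,$$
where $G$ is a finite sum of spaces $x_{k,p'}P_k$ that does not depend on $s$. If $P_j$ has weight $-\alpha_i$, one can take $G=0$. Thus $\sum_sx_{j,s}P_j\subset x_{j,0}P_j+G$, which proves Claim 2.

By the two claims and induction on height,
$$\mathcal B=\mathcal N\mathcal B',\qquad \mathcal B=\sum_l(\Lambda b_l)\mathcal N.\tag{2}$$
Here $\mathcal B'$ is a finite sum of weight spaces, and the $b_l$ are finitely many weight vectors.

Every layer $P$ of $L(\Psi)$ below the top satisfies $P=\sum_{i\notin J}\mathcal B_iP^{(i)}$, where $P^{(i)}$ is the layer higher by $\alpha_i$. By the first identity in (2) and induction, $P$ is generated over $\mathcal N$ by finitely many weight spaces.

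The $\tau_i^\pm$ with $i\notin J$ commute with $\mathcal N$ and preserve these finite-dimensional spaces. So they generate a finite-dimensional algebra of operators on each layer. Hence $\Lambda b_l$ has finite-dimensional image in $\operatorname{Hom}(P^{(i)},P)$.

By the second identity in (2), $P$ is a finite sum of homogeneous images of the $P^{(i)}$. By induction, it is bounded. ∎

**Proof of Theorem 1(a).** The top layer of $L(\Psi)$ is an outer tensor product over the components of $J$. By Lemma 9, it is bounded, and its twisted localization is simple and cuspidal over $A_J$. The set $S$ acts injectively on $L(\Psi)$. By Lemma 11, $M=L(\Psi)\langle x\rangle$ lies in $\mathcal W$.

The module $M$ is simple over $A[S^{-1}]$. So every nonzero $A$-submodule meets the top layer, and therefore contains it. It follows that root vectors with weights in $\Delta_J$ have no torsion on $M$. Hence $S$ acts bijectively on every submodule, and $M$ is simple.

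Proposition 3 applies to $M$ without a twist and gives the same set $J$. For $i\notin J$ not adjacent to $J$, the element $f_i$ commutes with $S$. It is locally nilpotent exactly when $\Psi_i$ is dominant. So the two definitions of $J'$ also agree.

**Proof of (b).** After a twist, Proposition 3 gives a top $J$-layer $N$ on which all $e_j,f_j$ with $j\in J$ are bijective. The algebra $Z_J$ acts on $N$ by scalars. Since weight spaces are finite-dimensional, $N$ is an outer tensor product of cuspidal modules for the components of $J$.

By §4.3, $N\cong L_J(\Psi)\langle x\rangle$, where $L_J(\Psi)$ is a simple highest weight $A_J$-module. On each component, $\Psi$ is standard and $x$ is regular.

The set $S$ acts bijectively on $M$, so $M\langle-x\rangle\in\mathcal W$. This module contains a highest weight vector of $\ell$-weight $\Psi$. By (F2), $\Psi$ is rational. Now $M$ and $M(J,\Psi,x)$ are simple modules with the same top layer, so they are isomorphic.

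For the original module, $R\setminus(-R)=w(\Delta^-\setminus\Delta_{J\cup J'})$. This set determines $J\cup J'$ and the coset $wW_{J\cup J'}$. Any element of the coset can serve as the twist, so we take the minimal one. This gives the uniqueness statement.

**Proof of (c).** The two modules are isomorphic exactly when their top layers are. A top layer is determined by its support, its $Z_J$-character and its tensor factors. Apply §4.4 to each factor. The operations used there change neither the $Z_J$-character nor the other factors. ∎

## 6. Proof of Theorem 2

Lemmas 1, 2 and 5 hold, with the same proofs, for the real roots of $\hat U$. They also apply to the $x^\pm_{i,r}$, which are images of Chevalley generators under the extended braid group. For fixed $i$, these elements generate a copy of $U_{q_i}(\widehat{\mathfrak{sl}}_2)$ [B].

### 6.1 The listed modules

In case (a), the argument of Claim 1 shows that $\hat U^-/\hat U^-(\hat U_J^-)_+$ has finite-dimensional layers. Here $\hat U^-$ is generated by the Chevalley generators $f_i$. Since cuspidal modules are bounded, the induced module has finite-dimensional weight spaces.

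In case (b), $A^0$ acts on the top $\delta$-string $\mathbb C[z^{\pm1}]$ of $L(\Psi)[z^{\pm1}]$ with image $\mathbb C[z^{\pm r}]$. This string generates the module and meets every nonzero submodule. So its $r$ simple summands generate $r$ simple summands of the module.

Twisted localization commutes with the loop construction. The localized summands are simple, because $S$ acts bijectively on every submodule.

Let $M$ be one of these summands, and let $V'\in\mathcal W$ be a simple $U_q(L\mathfrak g)$-quotient of $M$. The space $\operatorname{Hom}(M,V')$ is finite-dimensional, so $z^r$ has an eigenvector in it. Thus $V'$ is a quotient of $V[z^{\pm1}]/(z^r-c)$ for some $c\neq0$. This module is a sum of spectral twists of $V$. So $M$ determines $V$ up to such a twist.

### 6.2 The possible sets $R$

Let $M$ be simple with finite-dimensional weight spaces. For $\alpha\in\Delta$, the set $I_\alpha=\{k:\alpha+k\delta\in R\}$ is an interval. Call $\alpha$ *periodic* if each of $I_\alpha$ and $I_{-\alpha}$ is $\emptyset$ or $\mathbb Z$.

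*If $\alpha$ is not periodic, then $I_\alpha$ and $I_{-\alpha}$ are half-lines in the same direction.* Indeed, suppose that $I_\alpha\cup(-I_{-\alpha})$ omits two integers. The two reflections then give a translation preserving both intervals, so both are empty. Hence the union omits at most one integer. Also, if one interval is $\mathbb Z$ and the other is nonempty, then both are $\mathbb Z$ by convexity. The claim follows.

**Lemma 12.** *If multiplicities are bounded on each $\delta$-string of $M$, then all roots are periodic.*

*Proof.* Suppose not. After twisting, we may assume that $\alpha$ is simple and that $I_{\pm\alpha}$ are half-lines bounded above.

The sum $P$ of the weight spaces over a plane $\mu+\mathbb Z\alpha+\mathbb Z\delta$, with $\mu$ a weight, is a module for the rank one affine subalgebra. It is bounded, because each weight space injects into the $\delta$-string through $\mu$.

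Put $\gamma=\alpha+(\max I_\alpha)\delta$, and use the simple roots $a_1=-\gamma$ and $a_0=\gamma+\delta$. Then $f_1$ is injective on $P$. The proof of Proposition 3 gives either a singular vector, or an $a_1$-string that is killed by $e_0$ and on which $e_1,f_1$ are bijective. In the second case, twist as in Lemma 5 to obtain a singular vector.

Apply a power of $f_1$ to this vector if necessary, and pass to the simple quotient of the module it generates. We obtain a bounded simple highest weight module $L$ with $f_1$ injective.

The set $R(L)$ contains all negative real roots except possibly $-a_0$. So $L$ has maximal multiplicity far down every $\delta$-string, and $L[f_1^{-1}]/L$ vanishes there.

However, this quotient has a simple subquotient with an infinite top $a_1$-string. Its $T_1$-twist is again a highest weight module with $f_1$ injective. It therefore has infinite downward $\delta$-strings, a contradiction. ∎

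If some $I_\beta=\mathbb Z$, then every $M_{\mu+k\delta}$ injects into $M_{\mu+\beta}$. So Lemma 12 applies in that case.

### 6.3 Some root is not periodic

In this case no $I_\beta$ equals $\mathbb Z$. A periodic root $\beta$ then has $I_{\pm\beta}=\emptyset$, so translation by $\beta^\vee$ preserves $R$. Hence $\beta$ is orthogonal to all nonperiodic roots. Since $\Delta$ is irreducible, no root is periodic.

By convexity, all the half-lines point in the same direction. Using the Chevalley involution, we may assume that they are bounded above. Then $C(M)$ is a proper polyhedral cone with $-\delta$ in its interior.

The reflections in the set $F$ of Proposition 3 generate a group with no nontrivial translations, hence a finite group. So the proof of that proposition applies and gives $\varphi(\delta)>0$. The affine Weyl group then makes $\varphi$ dominant. We obtain a top cuspidal $J$-layer with $J\ne\hat I$. This is case (a).

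### 6.4 All roots are periodic

**The case $K_\delta^2\neq1$.** Suppose that $R\ne\emptyset$. Then the $\delta$-strings are bounded. For $s=2$ or $s=3$ we have $K_\delta^{2s}\ne1$. So the Heisenberg generators $h_{1,\pm1},h_{1,\pm s}$ give a module of linear growth over the second Weyl algebra. This contradicts Bernstein's inequality.

Thus $M$ is integrable. We may assume that it is of type 1 and has positive level. We show that it is a highest weight module; compare [CG].

Suppose that its degrees are unbounded above. There are only finitely many dominant weights of this level modulo $\delta$. So, for one of them, $\nu$, the weight $\nu+N\delta$ occurs for arbitrarily large $N$.

Fix $\alpha\in\Delta$. Weyl translations give weights $\nu+k\alpha+N'\delta$ with $k$ arbitrarily large and $N'\ge0$. Such a weight pairs positively with $\alpha+N'\delta$, so $\nu+(k-1)\alpha$ is a weight. This contradicts $\alpha\notin R$.

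So there is a top degree. It is an integrable $U_q(\mathfrak g)$-module and contains a highest weight vector. This is case (a).

**The case $K_\delta^2=1$.** A sign automorphism makes $K_\delta=1$. Apply Lemma 5 repeatedly at roots $\alpha\in\Delta$ with $\pm\alpha\in R$. Whenever such a step is possible, the $\delta$-strings are bounded, and they remain bounded. By Lemma 12, all roots remain periodic. So the process ends with a simple module $N$ satisfying $R\cap-R=\emptyset$.

For $\alpha\in\Delta\setminus R$, the rays in direction $\alpha$ in the support of $N$ are finite even modulo $\delta$. Indeed, let $\mu+k\alpha+l\delta$ be a weight with $k$ large. A root vector of weight $-\alpha-l\delta$ is injective on this weight space, either because $-\alpha\in R$ or by integrability. So $\mu+(k-1)\alpha$ is a weight, which bounds $k$.

The proof of Proposition 3 therefore applies to the support modulo $\delta$. It gives a $\delta$-string killed by all $x^+_{i,r}$. This string is graded-simple over the commutative algebra $A^0$. So the image of $A^0$ is $\mathbb C$ or $\mathbb C[z^{\pm r}]$.

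*Suppose that the image is $\mathbb C$.* Let $v$ span the string, with weight $\lambda$. If all $[\lambda_i]_i=0$, then $N$ is one-dimensional and $M=N$. This is case (a).

Otherwise choose $i$ with $[\lambda_i]_i\neq0$. For $a,s>0$, the Drinfeld relations give
$$x^+_{i,-a}\,x^-_{i,-s}\,x^-_{i,s}\,v=\bigl(c\,p^{a+s}+\delta_{as}[\lambda_i]_i\bigr)\,x^-_{i,-a}v,$$
where $c,p$ are constants. Also $x^-_{i,-a}v\ne0$, since $x^+_{i,a}$ sends it to $[\lambda_i]_iv$. The coefficient matrix has infinite rank. So the weight $\lambda-2\alpha_i$ has infinite multiplicity, which is impossible.

*Suppose that the image is $\mathbb C[z^{\pm r}]$.* Setting $z=1$ gives an $\ell$-weight $\Psi$. As in §6.1, $L(\Psi)[z^{\pm1}]$ is a sum of $r$ grading shifts of $N$.

Reverse the twisted localizations. We obtain a loop module $V_0[z^{\pm1}]$ that is a sum of $r$ grading shifts of $M$. So $V_0$ lies in $\mathcal W$. It is cyclic, being the image of $M$ under $z\mapsto1$.

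Let $V$ be a simple quotient of $V_0$. Then $M$ embeds in $V[z^{\pm1}]$. By Theorem 1 and §6.1, $M$ is a braid twist of a module in case (b). ∎
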